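\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\a}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\F}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\title{Uniform estimates for spherical functions and the regularity of positive definite functions on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a compact symmetric pair $(G,K)$ we prove that the spherical functions satisfy
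$$
|\ph_\mu(\exp H)|\le C\sum_{w\in W}\prod_{\a\in\Sigma^+}\bigl(1+|\ip{\a}{w\mu}\sin\ip{\a}{H}|\bigr)^{-m_\a/2},
$$
where $C$ is independent of both $\mu$ and $H$. Given a locally compact group $L$, we use this to determine, at every point of $G$, the optimal H\"older exponent in the $G$-variable of the $K$-bi-invariant positive definite functions on $G\times L$. At regular points this proves a conjecture of Dumas.

The estimate comes from a two-sided estimate for the Dunkl kernel of an arbitrary root system. We also obtain versions for Heckman--Opdam polynomials, for characters of compact Lie groups, and for bounded parts of symmetric spaces of non-compact type.
\end{abstract}

\section{Introduction}

In \cite{BPP} Berg, Peron and Porcu expanded the positive definite functions attached to a compact Gelfand pair $(G,K)$ and a locally compact group $L$. Write $\mathcal P(L)$ for the continuous positive definite functions on $L$, and $\mathcal P_K^\sharp(G,L)$ for those on $G\times L$ which are $K$-bi-invariant in the first variable. When $L$ is trivial we write $\mathcal P_K^\sharp(G)$. Let $Z$ be the set of spherical functions of $(G,K)$.

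\begin{thm}\label{thm:BPP}{\rm (Theorem 3.3 in \cite{BPP})} The functions in $\mathcal P_K^\sharp(G,L)$ are exactly the sums
\begin{equation}\label{eq:expand}
f(x,u)=\sum_{\ph\in Z}B(\ph)(u)\ph(x),\quad x\in G,\ u\in L,
\end{equation}
with $B(\ph)\in\mathcal P(L)$ and $\sum_{\ph}B(\ph)(e_L)<\infty$.
\end{thm}

Since $|B(\ph)(u)|\le B(\ph)(e_L)$, the coefficients have total mass at most $f(e_G,e_L)$. In \cite{BPP} this is combined with $|\ph|\le1$ to get uniform convergence. In the same way, any other estimate shared by all spherical functions is inherited by $f$. The purpose of this paper is to find such estimates when $G/K$ is a symmetric space, and to decide how smooth $f$ must be.

For spheres the question has been studied in detail, see \cite{Zi} and \cite{Ge}. The H\"older exponent $1/2$ for the two-dimensional sphere is the first step in Lafforgue's work on strong property (T), see \cite{La}, \cite{dlS}. For a compact symmetric pair with restricted roots $\Sigma\subset\fa$ and multiplicities $m_\a$, Dumas \cite{Du1} conjectured that the optimal regularity of bi-invariant matrix coefficients on the set of regular elements is $C^\kappa$, where
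\begin{equation}\label{eq:dumas}
\kappa=\frac12\min_{\la\in\fa\setminus\{0\}}\ \sum_{\a\in\Sigma^+,\ \ip\a\la\ne0}m_\a .
\end{equation}
He proved this in rank one and for group manifolds. In \cite{Du2} he proved it in general on an open subset of the regular set.

Behind the conjecture lies an older problem: to estimate spherical functions uniformly while the space variable and the spectral parameter both approach the walls. On non-compact spaces, Duistermaat, Kolk and Varadarajan \cite{DKV} treated space variables in compact sets of a fixed singularity type. Marshall \cite{Ma} treated bounded space variables and spectral parameters in a regular cone. Bounds uniform in both variables, but with a smaller exponent, are given in \cite{BP} and \cite{MT}. These papers use stationary phase. On compact spaces that method, applied to Clerc's integral formula \cite{Cl}, has given estimates near the identity \cite{Ma}, \cite{Du2}. Bounds of the shape \eqref{eq:main} below were proved by Li \cite{Li} for $SL(3,\R)$ and by Zhang \cite{Zh} for the characters of $SU(3)$. As far as we know, the general case has remained open.

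The notation in our main result is explained in Section 2.

\begin{thm}\label{thm:M} For a compact symmetric pair $(G,K)$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
|\ph_\mu(\exp H)|\le C\sum_{w\in W}\prod_{\a\in\Sigma^+}\bigl(1+|\ip{\a}{w\mu}\sin\ip{\a}{H}|\bigr)^{-m_\a/2}
\end{equation}
for all spherical functions $\ph_\mu$ and all $H\in\fa$.
\end{thm}

This reappears as Theorem~\ref{thm:main}, together with a matching lower bound in the mean. Through Theorem~\ref{thm:BPP} it gives the optimal regularity at every point of $G$, singular or not (Theorem~\ref{thm:reg}). The conjecture of Dumas is the case of a regular point.

The mechanism of Theorem~\ref{thm:BPP} has a parallel in the proof of \eqref{eq:main}. Near a given point we expand the function to be estimated in the Dunkl kernels of the roots which are singular there. We bound the total mass of the coefficients and sum, term by term, an estimate already known for those kernels. The coefficients are no longer positive. Their mass is controlled by Plancherel's theorem, once we know that they concentrate near one Weyl group orbit. Descent to the centralizer of a point is an idea of Harish-Chandra. The first order system satisfied by the Dunkl kernel was used for estimates in \cite{dJ1}, for asymptotics in \cite{RdJ}, and for bounds with one regular variable in \cite{Lg}.

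Section 2 collects the background. The results are stated in Section 3 and proved in Section 4. Sections 5 and 6 contain special cases, and Section 7 treats spaces of non-compact type.

\section{Harmonic analysis on root systems and symmetric pairs}

Let $\fa$ be a euclidean space of dimension $n$. By a {\it root system} we mean a finite set $R\subset\fa\setminus\{0\}$ which is stable under the reflections $\sigma_\a$, $\a\in R$. It may be empty or non-reduced, and it need not span $\fa$. We fix positive roots $R^+$, the reflection group $W$ and a $W$-invariant function $k:R\to[0,\infty[$, and we put $\gamma=\sum_{\a\in R^+}k_\a$. Two cases will be treated together.

\begin{enumerate}
\item[(E)] $X=\fa$, $s(t)=t$ and $\epsilon=0$.
\item[(T)] $R$ is crystallographic and spans $\fa$, $X=\fa/\Gamma$, $s(t)=\sin t$ and $\epsilon=1$. Here $\Gamma$ is the lattice generated by the vectors $2\pi\a/\ip\a\a$, $\a\in R$.
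\end{enumerate}
In case (T) we have $\ip\a\Gamma\subset\pi\Z$. In both cases $\sigma_\a$ fixes the points $x\in X$ with $s(\ip\a x)=0$. We equip $X$ with the measure
$$
d\omega(x)=\prod_{\a\in R^+}|s(\ip\a x)|^{2k_\a}\,dx,
$$
normalized to mass one in case (T). For $\xi\in\fa$ we define
\begin{equation}\label{eq:D}
D_\xi u=\partial_\xi u+\sum_{\a\in R^+}k_\a\ip\a\xi\Bigl(\frac{s'}{s}(\ip\a x)\,(u-u\circ\sigma_\a)-i\epsilon\,u\circ\sigma_\a\Bigr).
\end{equation}
Our estimates are expressed by the functions
$$
v(\la)=\prod_{\a\in R^+}(1+|\ip\a\la|)^{k_\a},\qquad
M(x,\la)=\sum_{w\in W}\prod_{\a\in R^+}\bigl(1+|s(\ip\a x)\ip\a{w\la}|\bigr)^{-k_\a}.
$$
Both are $W$-invariant in $\la$. We write $A\lesssim B$ for $A\le CB$, where $C$ is independent of the spectral parameters and of the points being estimated. We write $A\asymp B$ if $A\lesssim B\lesssim A$. Put $r_\la(\eta)=1+\dist(\eta,W\la)$. The inequality $1+|a|\le(1+|b|)(1+|a-b|)$ gives, for $x$ in a compact set,
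\begin{equation}\label{eq:temp}
v(\eta)\lesssim r_\la(\eta)^\gamma\, v(\la),\qquad M(x,\eta)\lesssim r_\la(\eta)^\gamma\, M(x,\la).
\end{equation}

In case (E) the $D_\xi$ are the Dunkl operators; the multiplicities of proportional roots are simply added. The following facts are in \cite{Dk}, \cite{dJ1}. The {\it Dunkl kernel} $e_\la(x)$ is the unique smooth solution of
$$
D_\xi e_\la=i\ip\la\xi e_\la\quad(\xi\in\fa),\qquad e_\la(0)=1 .
$$
It satisfies $e_\la(x)=e_x(\la)=e_{w\la}(wx)=\overline{e_{-\la}(x)}$ and $e_\la(tx)=e_{t\la}(x)$. It extends to an entire function of $\la$ with $|e_\la(x)|\lesssim\exp(|x|\,|{\rm Im}\,\la|)$. If $x'$ is orthogonal to $R$, then $e_\la(x+x')=e^{i\ip\la{x'}}e_\la(x)$. For a suitable $c>0$, the Dunkl transform $\F f(\eta)=c\int f\,\overline{e_\eta}\,d\omega$ preserves the Schwartz space and is unitary on $L^2(\omega)$. For Schwartz functions,
\begin{equation}\label{eq:inv}
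f(x)=c\int_\fa\F f(\eta)\,e_\eta(x)\,d\omega(\eta).
\end{equation}

In case (T) the $D_\xi$ are $i$ times the Cherednik operators of the root system $2R$, restricted to the compact torus. Let $P=\{\nu\in\fa\mid\ip\nu\Gamma\subset2\pi\Z\}$, let $P^+$ be the set of its dominant elements, and put $\rho=\sum_{\a\in R^+}k_\a\a$. By \cite[Section 2]{Op}, the trigonometric polynomials on $X$ have a basis $(E_\nu)_{\nu\in P}$, orthonormal in $L^2(\omega)$, such that
$$
D_\xi E_\nu=i\ip{\tilde\nu}\xi E_\nu,\qquad \tilde\nu\in W(\mu+\rho)\ \text{ when }\nu\in W\mu,\ \mu\in P^+ .
$$
The {\it Heckman--Opdam polynomial} $P_\mu$, $\mu\in P^+$, lies in the span of the $E_\nu$ with $\nu\in W\mu$. The $P_\mu$ form an orthogonal basis of the $W$-invariant trigonometric polynomials. We put $\F f(\nu)=\int f\,\overline{E_\nu}\,d\omega$, and we regard a function of $\eta\in\fa$ as a function on $P$ through $\eta=\tilde\nu$.

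In both cases $\F$ is then an isometry, into $L^2(\omega)$ or $\ell^2(P)$, and
\begin{equation}\label{eq:mult}
\F(D_\xi f)=i\ip\eta\xi\,\F f,\quad f\in C_c^\infty(X).
\end{equation}

We now turn to symmetric pairs, for which our references are \cite{He1}, \cite{He2} and \cite[Part I, Chapter 5]{HS}. Let $G$ be a compact, connected and simply connected Lie group, and let $K$ be the fixed point group of an involution of $G$. Other pairs are discussed in Remark~\ref{rem:cover}. Write $\mathfrak g=\mathfrak k\oplus\fp$, and let $\fa\subset\fp$ be maximal abelian. The restricted roots $\Sigma\subset\fa$ are normalized so that, on the orthogonal complement of $\fa$ in $\fp$, the operator $-({\rm ad}\,H)^2$ has the eigenvalues $\ip\a H^2$, $\a\in\Sigma^+$, with multiplicities $m_\a$.

We use case (T) with $R=\Sigma$ and $k_\a=m_\a/2$. The exponential map identifies $X/W$ with the double coset space $K\backslash G/K$, and $\omega$ corresponds to the Haar measure. The spherical functions are given by
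$$
\ph_\mu(\exp H)=P_\mu(H)/P_\mu(0),\quad\mu\in P^+ .
$$
The Laplacian of $G$ satisfies $\Delta\ph_\mu=-(|\mu|^2+2\ip\mu\rho)\ph_\mu$. If $\delta(\mu)$ denotes the dimension of the corresponding representation, then
\begin{equation}\label{eq:dim}
\|\ph_\mu\|_2^{-2}=\delta(\mu)\asymp v(\mu)^2 .
\end{equation}
The equality is Schur's orthogonality relation. The estimate follows from Weyl's dimension formula, since exactly $m_\a$ roots of $\mathfrak g$ restrict to $\a$.

\section{Main Results}

In this section $(G,K)$ is as in Section 2. The sum on the right of \eqref{eq:main} is then $M(H,\mu)$.

\begin{thm}\label{thm:main}
{\rm (i)} There is a constant $C$ such that
$$
|\ph_\mu(\exp H)|\le C\,M(H,\mu),\quad \mu\in P^+,\ H\in\fa .
$$
{\rm (ii)} For each $H\in\fa$ and $N>0$ there is a constant $C'$ such that
$$
M(H,\la)^2\le C'\sum_{\mu\in P^+}r_\la(\mu)^{-N}|\ph_\mu(\exp H)|^2,\quad\la\in\fa .
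$$
\end{thm}

Spherical functions have zeros, so some averaging is unavoidable in (ii).

\begin{defn} For $g\in K\exp(H)K$ we put
$$
\kappa(g)=\frac12\min_{\la\in\fa\setminus\{0\}}\sum\bigl\{m_\a\ \big|\ \a\in\Sigma^+,\ \sin\ip\a H\ne0,\ \ip\a\la\ne0\bigr\}.
$$
\end{defn}

This does not depend on the choice of $H$. The element $g$ is {\it regular} if $\sin\ip\a H\neq0$ for all $\a$, and then $\kappa(g)$ is the number \eqref{eq:dumas}. For $\tau\ge0$ we denote by $C^\tau$ the class of functions with $[\tau]$ continuous derivatives, the highest of which are H\"older of order $\tau-[\tau]$ when $\tau\notin\Z$.

\begin{thm}\label{thm:reg} Let $g\in G$ and $\kappa=\kappa(g)$.

{\rm (i)} There are a coordinate ball $V$ about $g$ and a constant $C$ with the following property. For every locally compact group $L$ and every $f\in\mathcal P_K^\sharp(G,L)$, the series \eqref{eq:expand} converges in $C^\kappa(V)$, uniformly in $u\in L$, and
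$$
\|f(\cdot,u)\|_{C^\kappa(V)}\le C f(e_G,e_L),\quad u\in L .
$$
{\rm (ii)} There is $f\in\mathcal P_K^\sharp(G)$ which is not of class $C^\tau$ in any neighbourhood of $g$, for any $\tau>\kappa$.
\end{thm}

By polarization, a bi-invariant matrix coefficient of a unitary representation is a linear combination of four functions from $\mathcal P_K^\sharp(G)$. Therefore Theorem~\ref{thm:reg} contains the conjecture of Dumas.

These results rest on two theorems in which no group is involved, and in which $k\ge0$ is arbitrary.

\begin{thm}\label{thm:dunkl} In case {\rm (E)} we have
$$
\sum_{w\in W}|e_{w\la}(x)|\asymp M(x,\la),\quad x,\la\in\fa,
$$
with constants depending only on $\fa$, $R$ and $k$.
\end{thm}

\begin{thm}\label{thm:HO} In case {\rm (T)} we have
$$
|P_\mu(x)|\lesssim\|P_\mu\|_2\,v(\mu)\,M(x,\mu),\quad\mu\in P^+,\ x\in X .
$$
\end{thm}

Since $t(1+a)\le1+ta$ for $0\le t\le1$ and $a\ge0$, we get a version in arbitrary rank of Bernstein's inequality for Legendre polynomials:

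\begin{cor} In case {\rm (T)} the functions $\|P_\mu\|_2^{-1}|P_\mu(x)|\prod_{\a\in R^+}|\sin\ip\a x|^{k_\a}$ are bounded uniformly in $\mu$ and $x$.
\end{cor}

\section{Proofs}

The first lemma also follows from the heat kernel bounds in \cite{ADH}. We include a short proof of Plancherel--P\'olya type.

\begin{lemma}\label{lem:L2} In case {\rm (E)}, for each $r>0$,
$$
\int_{|x|<r}|e_\la(x)|^2\,d\omega(x)\lesssim v(\la)^{-2},\quad\la\in\fa .
$$
\end{lemma}

\begin{proof} Let $f$ be smooth with compact support in $\{|x|<r\}$, and put $h=\F f$. This is a Schwartz function with an entire extension bounded by a multiple of $e^{r|{\rm Im}\,\eta|}$. By the Paley--Wiener theorem, $h=h*\vartheta$ (ordinary convolution) for a Schwartz function $\vartheta$ depending only on $r$.

Let $A=\max v|h|$ be attained at $\eta_0$. From $\nabla h=h*\nabla\vartheta$ and \eqref{eq:temp} we get $|\nabla h(\eta)|\lesssim A/v(\eta_0)$ for $|\eta-\eta_0|\le1$. Hence $|h|\ge A/(2v(\eta_0))$ on a ball $Q$ about $\eta_0$ whose radius is independent of $f$.

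There is $c'>0$, independent of $\eta_0$, such that the inequalities $|\ip\a\eta|\ge c'(1+|\ip\a{\eta_0}|)$, $\a\in R$, all hold on at least half of $Q$. Indeed, each of them fails only on a slab of width $O(c')$. Thus $\omega(Q)\gtrsim v(\eta_0)^2$, and so $A\lesssim\|h\|_2=\|f\|_2$. This says that $|\int f\,\overline{e_\la}\,d\omega|\lesssim\|f\|_2/v(\la)$. Now take the supremum over $f$.
\end{proof}

The next lemma, valid in both cases, localizes the coefficients of an approximate eigenfunction.

\begin{lemma}\label{lem:loc} Let $\Omega\subset X$ be open and $W$-invariant, and let $W$ act on a finite set $J$. Fix functions $b^\xi_{jl}\in C^\infty(\Omega)$, where $j,l\in J$ and $\xi$ runs through an orthonormal basis of $\fa$. Suppose that $u_j\in C^\infty(\Omega)$ and $\la_j\in\fa$ satisfy
\begin{equation}\label{eq:sys}
u_j\circ\sigma_\a=u_{\sigma_\a j},\qquad D_\xi u_j=i\ip{\la_j}\xi u_j+\sum_{l\in J}b^\xi_{jl}u_l .
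\end{equation}
Put $r(\eta)=1+\min_j|\eta-\la_j|$. Then, for $\chi\in C_c^\infty(\Omega)$ and $N=0,1,\dots$,
$$
\|r^N\F(\chi u_j)\|_2\le C\max_l\|u_l\|_{L^2(\Omega,\omega)},
$$
where $C$ does not depend on the functions $u_l$ or the vectors $\la_l$.
\end{lemma}

\begin{proof} For $N=0$ this holds because $\F$ is an isometry. By \eqref{eq:D},
$$
D_\xi(\chi u)=\chi D_\xi u+(\partial_\xi\chi)u+\sum_{\a\in R^+}k_\a\ip\a\xi\Bigl(\frac{s'}s(\ip\a x)+i\epsilon\Bigr)(\chi-\chi\circ\sigma_\a)\,(u\circ\sigma_\a).
$$
The function $\chi-\chi\circ\sigma_\a$ vanishes on the hypersurfaces where $s'/s$ has its simple poles. So the coefficient of $u\circ\sigma_\a$ belongs to $C_c^\infty(\Omega)$. By \eqref{eq:sys} and \eqref{eq:mult},
$$
i\ip{\eta-\la_j}\xi\,\F(\chi u_j)=\sum_l\F(\chi^\xi_{jl}u_l),
$$
with functions $\chi^\xi_{jl}\in C_c^\infty(\Omega)$ which do not depend on the $u_l$ or the $\la_l$. Consequently
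$$
r\,|\F(\chi u_j)|\le|\F(\chi u_j)|+\sum_{\xi,l}|\F(\chi^\xi_{jl}u_l)| .
$$
Multiply by $r^{N-1}$ and use induction on $N$.
\end{proof}

We next describe $X$ near a point $z$. The set $R_z=\{\a\in R\mid s(\ip\a z)=0\}$ is a root system, because its reflections fix $z$. We denote by $W_z$, $D^z_\xi$, $e^z_\la$, $\omega_z$, $\F_z$, $v_z$ and $M_z$ the objects of case (E) for $R_z$ and the restriction of $k$.

Choose a ball $U\subset\fa$ about $0$ so small that the balls $z'+U$, $z'\in Wz$, are embedded in $X$ and disjoint, and that for $y\in U$
$$
|s(\ip\a{z+y})|\asymp|\ip\a y|\quad(\a\in R_z),\qquad|s(\ip\a{z+y})|\asymp1\quad(\a\notin R_z).
$$
Put $\Omega=Wz+U$. On $U$ the measures $d\omega(z+y)$ and $d\omega_z(y)$ are comparable. Since $v$ is $W$-invariant and $v_z$ is $W_z$-invariant, a comparison of the factors gives
\begin{equation}\label{eq:star}
v(\la)M(z+y,\la)\asymp\sum_{w\in W}v_z(w\la)M_z(y,w\la),\quad y\in U,\ \la\in\fa .
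\end{equation}
For $\a\in R_z$ we have $\sigma_\a(z+y)=z+\sigma_\a y$, and $(s'/s)(\ip\a{z+y})-1/\ip\a y$ is smooth on $U$. For the other roots $(s'/s)(\ip\a{z+y})$ is itself smooth. Hence
\begin{equation}\label{eq:local}
(D_\xi u)(z+y)=D^z_\xi[u(z+\cdot)](y)+b^\xi_0(y)u(z+y)+\sum_{\a\in R^+}b^\xi_\a(y)\,u(\sigma_\a(z+y)),
\end{equation}
with fixed smooth coefficients. The same holds at every point of $Wz$.

\begin{prop}\label{prop:desc} Let $z$, $U$ and $\Omega$ be as above.

{\rm (i)} Assume that $|e^z_\eta(y)|\lesssim M_z(y,\eta)$ for all $y,\eta\in\fa$. If $\la\in\fa$ and $u\in C^\infty(X)$ satisfy $D_\xi u=i\ip\la\xi u$ for all $\xi$, then
$$
|u(x)|\lesssim\|u\|_{L^2(\Omega,\omega)}\,v(\la)\,M(x,\la),\quad x\in z+\tfrac12U .
$$
{\rm (ii)} For every $\la\in\fa$ there is $f_\la\in C_c^\infty(z+U)$ such that $f_\la(z+y)=e^z_\la(y)$ for $y\in\frac12U$ and, for each $N$,
$$
\|r_\la^N\F f_\la\|_2\lesssim v_z(\la)^{-1}.
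$$
\end{prop}

\begin{proof} Fix $\chi\in C_c^\infty(U)$ with $\chi=1$ on $\frac12U$.

(i) Put $u_w(y)=u(w^{-1}(z+y))$ for $w\in W$, $y\in U$. Then $u_w\circ\sigma_\a=u_{\sigma_\a w}$ for $\a\in R_z$. Without its $\epsilon$-term the operator \eqref{eq:D} is $W$-equivariant, and the $\epsilon$-term has constant coefficients. Therefore
$$
D_\xi(u\circ w^{-1})-i\ip{w\la}\xi\,u\circ w^{-1}
$$
is a fixed linear combination of the functions $u\circ w'$, $w'\in W$. By \eqref{eq:local}, the $u_w$ satisfy \eqref{eq:sys} on $U$ for the operators $D^z_\xi$, with $J=W$ and $\la_w=w\la$. Lemma~\ref{lem:loc}, applied to $R_z$, gives
$$
\|r_\la^N\F_z(\chi u_1)\|_2\lesssim\|u\|_{L^2(\Omega,\omega)} .
$$
We expand $\chi u_1$ by \eqref{eq:inv} and insert the assumed bound for $e^z_\eta$. For $y\in\frac12U$ the Cauchy--Schwarz inequality yields
$$
|u(z+y)|^2\lesssim\|u\|^2_{L^2(\Omega,\omega)}\sum_{w\in W}\int_\fa(1+|\eta-w\la|)^{-2N}M_z(y,\eta)^2\,v_z(\eta)^2\,d\eta ,
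$$
because the density of $\omega_z$ is at most $v_z^2$. Take $2N>4\gamma+n$. By \eqref{eq:temp} for $R_z$, the integral is $\lesssim v_z(w\la)^2M_z(y,w\la)^2$. The claim follows from \eqref{eq:star}.

(ii) Define $u$ on $\Omega$ by $u(z+y)=e^z_\la(y)$, and $u=0$ on the other balls. Put $u_w=u\circ w^{-1}$. On a ball $z'+U$ the function $u_w$ is either zero or the Dunkl kernel of $R_{z'}$ with parameter $w\la$. In either case the Dunkl operator of $R_{z'}$ in the direction $\xi$ multiplies it by $i\ip{w\la}\xi$. By \eqref{eq:local}, the $u_w$ satisfy \eqref{eq:sys} on $\Omega$ with $\la_w=w\la$. Their norms are $\lesssim v_z(\la)^{-1}$ by Lemma~\ref{lem:L2}. Now apply Lemma~\ref{lem:loc} to $f_\la(z+y)=\chi(y)u(z+y)$.
\end{proof}

{\it Proof of Theorem~\ref{thm:dunkl}.} We use induction on the dimension of the span of $R$. If $x$ is orthogonal to $R$, then $|e_\la(x)|=1$ and $M(x,\la)=|W|$. This covers the empty root system.

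Both sides of the estimate are unchanged when $x$ is projected onto the span of $R$, and when $(x,\la)$ is replaced by $(x/t,t\la)$, $t>0$. So we may assume that $x$ lies on the unit sphere of that span. By compactness it is enough to treat $x=z+y$, where $z$ is a fixed point of this sphere and $y\in\frac12U$. The system $R_z$ has smaller rank, so the theorem holds for it.

The upper bound follows at once from Proposition~\ref{prop:desc}(i) with $u=e_\la$ and Lemma~\ref{lem:L2}.

For the lower bound take $2N>4\gamma+n$ and put
$$
I(\la)=\int_\fa r_\la(\eta)^{-2N}|e_\eta(x)|^2\,d\omega(\eta).
$$
Applying \eqref{eq:inv} to $f_{w\la}$ gives $v_z(w\la)|e^z_{w\la}(y)|\lesssim I(\la)^{1/2}$ for all $w\in W$. The lower bound for $R_z$ and \eqref{eq:star} now give
$$
v(\la)^2M(x,\la)^2\lesssim I(\la).
$$
By the upper bound and \eqref{eq:temp}, the part of $I(\la)$ where $\dist(\eta,W\la)>r$ is at most $o(1)\,v(\la)^2M(x,\la)^2$ as $r\to\infty$, uniformly in $x$ and $\la$. We fix $r$ so large that this part can be absorbed. The remaining region has measure $\lesssim v(\la)^2$. Thus the $W$-invariant function
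$$
S(\eta)=\sum_{w\in W}|e_{w\eta}(x)|^2
$$
has the following property: for each $\la$ there is $\eta$ with $|\eta-\la|\le r$ and $S(\eta)\gtrsim M(x,\la)^2$.

It remains to move from $\eta$ to $\la$, and we do so by the computation used in \cite{dJ1} to bound the kernel. Put $h_w(\eta)=e_{wx}(\eta)$, so that $S=\sum_w|h_w|^2$. The eigenvalue equations for the $h_w$ give
$$
\partial_\xi S(\eta)=-\sum_{\a\in R^+}k_\a\frac{\ip\a\xi}{\ip\a\eta}\sum_{w\in W}|h_w(\eta)-h_{\sigma_\a w}(\eta)|^2 .
$$
Hence $S(\la+\xi)\le S(\la)$ whenever $\la$ and $\xi$ lie in the closed positive chamber; on the walls this follows by continuity. Fix $\xi_0$ such that the closed ball of radius $r$ about $\xi_0$ lies in the chamber. Given $\la$ in the closed chamber, choose $\eta$ as above for the parameter $\la+\xi_0$. Then $\eta-\la$ lies in the chamber, and by \eqref{eq:temp}
$$
S(\la)\ge S(\eta)\gtrsim M(x,\la+\xi_0)^2\gtrsim M(x,\la)^2 .
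$$
By $W$-invariance this holds for all $\la$. \hfill$\square$

\medskip
{\it Proof of Theorem~\ref{thm:HO}.} By Theorem~\ref{thm:dunkl}, the assumption of Proposition~\ref{prop:desc}(i) holds at every point of the torus. We cover the torus by finitely many balls $z+\frac12U$. For $\nu\in W\mu$ we obtain, using \eqref{eq:temp},
$$
|E_\nu(x)|\lesssim v(\tilde\nu)M(x,\tilde\nu)\asymp v(\mu)M(x,\mu).
$$
Finally, $P_\mu$ is a linear combination of these $E_\nu$ with coefficients of modulus at most $\|P_\mu\|_2$. \hfill$\square$

\medskip
{\it Proof of Theorem~\ref{thm:main}.} Part (i) is Theorem~\ref{thm:HO} combined with \eqref{eq:dim}.

For (ii), let $z$ be the class of $H$, and regard the $\ph_\mu$ as functions on $X$. Take $f_\la$ from Proposition~\ref{prop:desc}(ii) and put $F=\sum_{w\in W}f_\la\circ w$. Then $F(z)$ is the order of the stabilizer of $z$, so $F(z)\ge1$. The $W$-invariant function $F$ has the orthogonal expansion
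$$
F=\sum_{\mu\in P^+}c_\mu\,\delta(\mu)^{1/2}\ph_\mu,\qquad c_\mu=|W|\,\delta(\mu)^{1/2}\int_X f_\la\,\overline{\ph_\mu}\,d\omega .
$$
The function $\delta(\mu)^{1/2}\ph_\mu$ is a unit vector in the span of the $E_\nu$, $\nu\in W\mu$. Hence $|c_\mu|^2\le|W|^2\sum_{\nu\in W\mu}|\F f_\la(\nu)|^2$. For these $\nu$ we have $r_\la(\tilde\nu)\asymp r_\la(\mu)$, and so, for each $N$,
$$
\sum_{\mu}r_\la(\mu)^{2N}|c_\mu|^2\lesssim v_z(\la)^{-2}.
$$
In particular the expansion converges uniformly, and its sum is the continuous function $F$. We evaluate it at $z$ and use the Cauchy--Schwarz inequality, \eqref{eq:dim} and \eqref{eq:temp}. This gives
$$
1\lesssim\frac{v(\la)^2}{v_z(\la)^2}\sum_\mu r_\la(\mu)^{2\gamma-2N}|\ph_\mu(\exp H)|^2 .
$$
The same holds with $w\la$ in place of $\la$, and $M(H,\la)\asymp\sum_wv_z(w\la)/v(\la)$ by \eqref{eq:star}. Since $N$ is arbitrary, (ii) follows. \hfill$\square$

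\medskip
{\it Proof of Theorem~\ref{thm:reg}.} Let $g\in K\exp(H)K$, and let $\Sigma'$ be the set of positive roots with $\sin\ip\a H\ne0$.

(i) If $\la_0$ is a unit vector, the roots not orthogonal to $\la_0$ stay bounded away from zero near $\la_0$. Covering the unit sphere of $\fa$ by finitely many such neighbourhoods, we get
$$
\prod_{\a\in\Sigma'}(1+|\ip\a\la|)^{m_\a/2}\gtrsim(1+|\la|)^\kappa,\quad\la\in\fa .
$$
Theorem~\ref{thm:main}(i) therefore gives $|\ph_\mu|\lesssim(1+|\mu|)^{-\kappa}$ on a fixed neighbourhood of $g$. We apply interior elliptic estimates to the eigenvalue equation of $\ph_\mu$, on balls of radius comparable to $(1+|\mu|)^{-1}$. On a smaller coordinate ball $V$ this gives
$$
\|\ph_\mu\|_{C^j(V)}\lesssim(1+|\mu|)^{j-\kappa},\quad j=0,1,\dots
$$
If $\kappa$ is an integer, the $\ph_\mu$ are thus bounded in $C^\kappa(V)$. Otherwise $\kappa=j+\frac12$. The values of a derivative of order $j$ at two points at distance $t$ then differ by at most a constant times
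$$
\min\bigl((1+|\mu|)^{-1/2},\,(1+|\mu|)^{1/2}t\bigr)\le t^{1/2},
$$
and the same conclusion holds. Now (i) follows from Theorem~\ref{thm:BPP} and the M-test in the Banach space $C^\kappa(V)$.

(ii) We first show that the $\ph_\mu$ are unbounded in $C^\tau(V)$ for every non-integer $\tau>\kappa$ and every coordinate ball $V$ about $g$. Suppose they are bounded. Choose integers $j,q$ with $\tau<2j<q$, and put $\theta=(2j-\tau)/(q-\tau)$. We have $\|\ph_\mu\|_{C^q(V)}\lesssim(1+|\mu|)^q$, since $|\ph_\mu|\le1$. The interpolation inequality for H\"older norms gives, for $\mu\ne0$,
$$
|\ph_\mu(g)|\le|\mu|^{-2j}|\Delta^j\ph_\mu(g)|\lesssim|\mu|^{-2j}\|\ph_\mu\|_{C^\tau(V)}^{1-\theta}\|\ph_\mu\|_{C^q(V)}^\theta\lesssim|\mu|^{q\theta-2j}.
$$
As $q\to\infty$ the exponent tends to $-\tau$. Hence $|\ph_\mu(g)|\lesssim(1+|\mu|)^{-\tau'}$ for some $\tau'>\kappa$. Theorem~\ref{thm:main}(ii) with large $N$ then gives $M(H,\la)\lesssim(1+|\la|)^{-\tau'}$. But if $\la_0$ attains the minimum in the definition of $\kappa$, then $M(H,t\la_0)\gtrsim t^{-\kappa}$ for $t\ge1$. This is a contradiction.

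By Theorem~\ref{thm:BPP} we may identify $\mathcal P_K^\sharp(G)$ with the positive cone of $\ell^1(P^+)$, a complete metric space. For $\tau$ and $V$ as above and $m\in\mathbb N$, the set
$$
\{f\in\mathcal P_K^\sharp(G)\mid\|f\|_{C^\tau(V)}\le m\}
$$
is closed by the Arzel\`a--Ascoli theorem. If it had an interior point $f$, it would contain $f+\varepsilon\ph_\mu$ for some $\varepsilon>0$ and all $\mu$, which we have just excluded. Let $\tau$ run through the non-integer rationals above $\kappa$, and let $V$ run through a countable neighbourhood base at $g$. Baire's theorem provides a function outside all these sets. \hfill$\square$

\begin{rem}\label{rem:cover}{\rm Theorems~\ref{thm:main} and \ref{thm:reg} hold for every symmetric pair whose group is compact, connected and semisimple. Lifting to the universal cover gives a pair $(G,K')$, where $K'$ has identity component $K$. Its spherical functions are among the $\ph_\mu$, so the upper estimates are inherited.

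For the lower estimates put $\Gamma'=\{H\in\fa\mid\exp H\in K'\}$. Then $\Gamma'/\Gamma$ is finite and $K'=K\exp\Gamma'$. A $K$-bi-invariant function is therefore $K'$-bi-invariant exactly when it is $\Gamma'$-periodic on $\fa$. In the proof of Theorem~\ref{thm:main}(ii), shrink $U$ and define $F$ by summing over $W\ltimes(\Gamma'/\Gamma)$ instead of $W$. Only spherical functions of $(G,K')$ then occur in its expansion, and the rest of the argument is unchanged.}
\end{rem}

\section{The spheres and the pair $(SU(q),SO(q))$}

For the sphere $\mathbb S^d$, $d\ge2$, there is one positive root, of multiplicity $d-1$. The spherical functions are the normalized Gegenbauer polynomials $c_j(d,\cdot)$, and \eqref{eq:main} is the classical estimate
$$
|c_j(d,\cos t)|\le C(1+j|\sin t|)^{-(d-1)/2}.
$$
We have $\kappa=(d-1)/2$ except at the two poles, in agreement with \cite{Zi}, \cite{Du1}.

For $(SU(q),SO(q))$ the space $\fa$ consists of the matrices $H=i\,{\rm diag}(h_1,\dots,h_q)$ of trace zero. The roots are $h_j-h_l$, each of multiplicity one. Thus
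$$
|\ph_\mu(\exp H)|\le C\sum_{w\in S_q}\prod_{j<l}\bigl(1+|(\mu_{w(j)}-\mu_{w(l)})\sin(h_j-h_l)|\bigr)^{-1/2}.
$$

\begin{thm} Let $g\in SU(q)$, and let $p$ be the largest multiplicity of an eigenvalue of $gg^T$. Then the optimal regularity at $g$ of the functions in $\mathcal P^\sharp_{SO(q)}(SU(q),L)$ is $C^{(q-p)/2}$.
\end{thm}

\begin{proof} If $g\in K\exp(H)K$, the eigenvalues of $gg^T$ are the numbers $e^{2ih_j}$. Join $j$ and $l$ by an edge when $e^{2ih_j}\ne e^{2ih_l}$. Then $2\kappa(g)$ is the smallest number of edges joining the two parts of a non-trivial partition of $\{1,\dots,q\}$. It is at most the minimal degree $q-p$, and it is zero if $p=q$.

If $p<q$, the graph has diameter at most two. In one of the two parts, every vertex therefore has a neighbour in the other part. Fix a vertex in that part. Each of its neighbours accounts for a different crossing edge, so there are at least $q-p$ such edges. Hence $\kappa(g)=(q-p)/2$, and Theorem~\ref{thm:reg} applies.
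\end{proof}

\section{Characters of compact Lie groups}

Let $G_0$ be compact, connected and simply connected, with Cartan subalgebra $\mathfrak t$. Normalize the roots so that $\Ad(\exp H)$ acts on the root spaces by $e^{i\ip\a H}$. Take $G=G_0\times G_0$, let $K$ be the diagonal, and identify $\mathfrak t$ with $\fa$ by $H\mapsto(H/2,-H/2)$. The restricted roots are $H\mapsto\ip\a H/2$, each of multiplicity two, and the spherical functions are the normalized characters.

Since $(1+a)/(1+ta)\asymp\min(1+a,1/t)$ for $0\le t\le1$ and $a\ge0$, Theorem~\ref{thm:main} and \eqref{eq:dim} give:

\begin{thm} The character $\chi_\mu$ of $G_0$ with highest weight $\mu$ satisfies
$$
|\chi_\mu(\exp H)|\le C\sum_{w\in W}\prod_{\a>0}\min\Bigl(1+|\ip\a{w\mu}|,\ \frac1{|\sin(\ip\a H/2)|}\Bigr),\quad H\in\mathfrak t,
$$
where $C$ depends only on $G_0$ and the inner product.
\end{thm}

\section{An extension to spaces of non-compact type}

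Let $G$ now be a connected semisimple Lie group with finite centre and maximal compact subgroup $K$. Let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition, and let $\fa\subset\fp$ be maximal abelian, with restricted roots $\Sigma$ and multiplicities $m_\a$. For $\la\in\fa$ let $\ph_\la$ be the spherical function of the unitary principal series. The spherical functions of the Cartan motion group are
$$
\psi_\zeta(Y)=\int_Ke^{i\ip\zeta{\Ad(k)Y}}\,dk,\quad\zeta,Y\in\fp .
$$
We use case (E) with $R=\Sigma$ and $k_\a=m_\a/2$, and we need two known formulas. First,
\begin{equation}\label{eq:flat}
\psi_\la(H)=\frac1{|W|}\sum_{w\in W}e_{w\la}(H),\quad\la,H\in\fa,
\end{equation}
see \cite{dJ2}. Second, by a theorem of Duistermaat \cite{Dui} there is a smooth function $b$ on $\fp$, independent of $\la$, such that
\begin{equation}\label{eq:dui}
\ph_\la(\exp Y)=\int_Ke^{i\ip\la{\Ad(k)Y}}\,b(\Ad(k)Y)\,dk,\quad Y\in\fp .
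\end{equation}

\begin{thm} For all $\la,H\in\fa$ we have
$$
|\psi_\la(H)|\le C\sum_{w\in W}\prod_{\a\in\Sigma^+}\bigl(1+|\ip\a H\ip\a{w\la}|\bigr)^{-m_\a/2}.
$$
The same estimate holds for $|\ph_\la(\exp H)|$ when $H$ stays in a compact set $Q\subset\fa$, with $C$ depending on $Q$.
\end{thm}

\begin{proof} The first claim follows from \eqref{eq:flat} and Theorem~\ref{thm:dunkl}.

On the compact set $\Ad(K)Q$ we can write $b(Y)=\int_\fp\beta(\zeta)e^{i\ip\zeta Y}d\zeta$ with a Schwartz function $\beta$. Then \eqref{eq:dui} becomes
$$
\ph_\la(\exp H)=\int_\fp\beta(\zeta)\,\psi_{\la+\zeta}(H)\,d\zeta,\quad H\in Q .
$$
The function $\psi_{\la+\zeta}$ depends only on the point $\eta$ where the $K$-orbit of $\la+\zeta$ meets the closed positive chamber. The map from $\fp$ to the chamber does not increase distances, so $\dist(\eta,W\la)\le|\zeta|$. The first claim and \eqref{eq:temp} give
$$
|\psi_{\la+\zeta}(H)|\lesssim(1+|\zeta|)^\gamma M(H,\la),
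$$
and we integrate this against $|\beta|$.
\end{proof}

\begin{rem}{\rm This removes the regularity assumptions from the upper bounds for $\ph_\la$ in \cite{DKV} and \cite{Ma}, and it extends the estimate of \cite{Li} to all semisimple groups. We make no claim about the dependence of the constant on $Q$.}
\end{rem}

\begin{thebibliography}{xx}
\bibitem{ADH} J.-Ph.~Anker, J.~Dziuba\'nski and A.~Hejna, Harmonic functions, conjugate harmonic functions and the Hardy space $H^1$ in the rational Dunkl setting. J. Fourier Anal. Appl. {\bf 25} (2019), 2356--2418.

\bibitem{BPP} C.~Berg, A.~P.~Peron and E.~Porcu, Orthogonal expansions related to compact Gelfand pairs. Expo. Math. {\bf 36} (2018), 259--277.

\bibitem{BP} V.~Blomer and A.~Pohl, The sup-norm problem on the Siegel modular space of rank two. Amer. J. Math. {\bf 138} (2016), 999--1027.

\bibitem{Cl} J.-L.~Clerc, Fonctions sph\'eriques des espaces sym\'etriques compacts. Trans. Amer. Math. Soc. {\bf 306} (1988), 421--431.

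\bibitem{Dui} J.~J.~Duistermaat, On the similarity between the Iwasawa projection and the diagonal part. M\'em. Soc. Math. France {\bf 15} (1984), 129--138.

\bibitem{DKV} J.~J.~Duistermaat, J.~A.~C.~Kolk and V.~S.~Varadarajan, Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups. Compositio Math. {\bf 49} (1983), 309--398.

\bibitem{Du1} G.~Dumas, Regularity of matrix coefficients of a compact symmetric pair of Lie groups. Trans. Amer. Math. Soc. {\bf 377} (2024).

\bibitem{Du2} G.~Dumas, Regularity of $K$-finite matrix coefficients of semisimple Lie groups. Preprint, 2024.

\bibitem{Dk} C.~F.~Dunkl, Integral kernels with reflection group invariance. Canad. J. Math. {\bf 43} (1991), 1213--1227.

\bibitem{Ge} Y.~Ge, Optimal differentiability of isotropic positive definite functions on even-dimensional spheres. arXiv:2608.26092.

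\bibitem{HS} G.~Heckman and H.~Schlichtkrull, Harmonic Analysis and Special Functions on Symmetric Spaces. Academic Press, 1994.

\bibitem{He1} S.~Helgason, Differential Geometry, Lie Groups, and Symmetric Spaces. Academic Press, 1978.

\bibitem{He2} S.~Helgason, Groups and Geometric Analysis. Academic Press, 1984.

\bibitem{dJ1} M.~F.~E.~de Jeu, The Dunkl transform. Invent. Math. {\bf 113} (1993), 147--162.

\bibitem{dJ2} M.~F.~E.~de Jeu, Paley--Wiener theorems for the Dunkl transform. Trans. Amer. Math. Soc. {\bf 358} (2006), 4225--4250.

\bibitem{La} V.~Lafforgue, Un renforcement de la propri\'et\'e (T). Duke Math. J. {\bf 143} (2008), 559--602.

\bibitem{Lg} L.~Langen, Uniform bounds on the Dunkl kernel. Preprint.

\bibitem{Li} X.~Li, An estimate for spherical functions on $SL(3,\R)$. Preprint, 2019.

\bibitem{Ma} S.~Marshall, $L^p$ norms of higher rank eigenfunctions and bounds for spherical functions. J. Eur. Math. Soc. {\bf 18} (2016), 1437--1493.

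\bibitem{MT} J.~Matz and N.~Templier, Sato--Tate equidistribution for families of Hecke--Maass forms on $SL(n,\R)/SO(n)$. Algebra Number Theory {\bf 15} (2021), 1343--1428.

\bibitem{Op} E.~M.~Opdam, Harmonic analysis for certain representations of graded Hecke algebras. Acta Math. {\bf 175} (1995), 75--121.

\bibitem{RdJ} M.~R\"osler and M.~de Jeu, Asymptotic analysis for the Dunkl kernel. J. Approx. Theory {\bf 119} (2002), 110--126.

\bibitem{dlS} M.~de la Salle, Analysis on simple Lie groups and lattices. arXiv:2204.12381.

\bibitem{Zh} Y.~Zhang, Pointwise character bounds for $SU(3)$. Preprint.

\bibitem{Zi} J.~Ziegel, Convolution roots and differentiability of isotropic positive definite functions on spheres. Proc. Amer. Math. Soc. {\bf 142} (2014), 2063--2077.
\end{thebibliography}
\end{document}
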